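\documentclass[11pt]{article}
\usepackage{a4}
\usepackage[centertags]{amsmath}
\usepackage{amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\title{A global compactness theorem for 4d Ricci shrinkers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\providecommand{\abs}[1]{\lvert #1\rvert}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Rc}{Rc}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\D}{\nabla}
\newcommand{\sN}{\mathcal{N}}
\newcommand{\sB}{\mathcal{B}}
\newcommand{\sS}{\mathcal{S}}
\newcommand{\ul}{\underline}
\newcommand{\eps}{\varepsilon}
\newtheoremstyle{break}{12pt}{12pt}{\itshape}{}{\bfseries}{}{\newline}{\thmname{#1}\thmnumber{ #2}\thmnote{ \normalfont{(#3)}}}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\theoremstyle{break}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}
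\numberwithin{equation}{section}
\begin{document}
\maketitle

\begin{abstract}
Haslhofer and M\"uller \cite{HM15} showed that 4d Ricci shrinkers with entropy bounded below subconverge to orbifolds. Their estimates are local and allow infinitely many singular points in the limit. We bound the number of singular points in terms of the entropy. We also show that, away from a bounded number of points, the scalar curvature controls the Riemann tensor uniformly on the whole manifold. In particular, every 4d Ricci shrinker satisfies $\abs{\Rm}\leq CR$, without any curvature assumption. The proof counts bubbles by means of the pointed Nash entropy.
\end{abstract}

\section{Introduction}

This note turns the compactness theorem for 4d Ricci shrinkers of Haslhofer--M\"uller \cite{HM15} into a global statement. By a \emph{Ricci shrinker} we mean a complete connected Riemannian manifold $(M,g)$ with a smooth function $f$ satisfying
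\begin{equation}\label{soliton}
\Rc+\Hess f=\tfrac12 g.
\end{equation}
We fix the additive constant in $f$ by requiring
\begin{equation}\label{normalization}
R+\abs{\D f}^2=f,
\end{equation}
and take a minimum point $p$ of $f$ as basepoint. In dimension four, Perelman's entropy is then given by
\begin{equation}
\mu(g)=\log\int_M(4\pi)^{-2}e^{-f}\,dV.
\end{equation}
(The potential used in \cite{HM11,HM15} is $f+\mu(g)$.)

The theorem of \cite{HM15} says that every sequence of 4d Ricci shrinkers with $\mu(g_i)\geq\ul\mu>-\infty$ subconverges, in the pointed orbifold Cheeger--Gromov sense of \cite[Sec.~3]{HM11}, to an orbifold Ricci shrinker. It rests on the estimate
\begin{equation}\label{oldbound}
\int_{B_r(p)}\abs{\Rm}^2\,dV\leq C_{\ul\mu}(r).
\end{equation}
This bounds the number of singular points in each ball, but not their total number. It also gives no pointwise bound for the curvature at infinity, even for a single smooth shrinker. We obtain both, under the same hypothesis.

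\begin{thm}[Global compactness theorem for 4d Ricci shrinkers]\label{main}
For every $\ul\mu>-\infty$ there are $N,C<\infty$ with the following property. Any sequence $(M_i,g_i,f_i,p_i)$ of 4d Ricci shrinkers with $\mu(g_i)\geq\ul\mu$ subconverges, in the pointed orbifold Cheeger--Gromov sense, to an orbifold Ricci shrinker $M_\infty$ with at most $N$ singular points. More precisely, the convergence is smooth away from a nonempty set $\sB_\infty\subset M_\infty$ of at most $N$ points, and
\[
\abs{\Rm}\leq C\big(R+d(\cdot,\sB_\infty)^{-2}\big)\quad\text{on }M_\infty\setminus\sB_\infty.
\]
\end{thm}

Theorem \ref{main} comes from the following replacement for \eqref{oldbound}, in which no radius appears. It therefore also controls the bubbles that escape to infinity along the sequence. We write $\varrho=1+d(\cdot,p)$ and $a_+=\max\{a,0\}$.

\begin{thm}[Global curvature estimate]\label{estimate}
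For every $\ul\mu>-\infty$ there are $N,C<\infty$ such that each 4d Ricci shrinker with $\mu(g)\geq\ul\mu$ contains a set $\sB\ni p$ of at most $N$ points with
\begin{equation}\label{pointwise}
\abs{\Rm}\leq C\big(R+d(\cdot,\sB)^{-2}\big)\quad\text{on }M\setminus\sB.
\end{equation}
Moreover,
\begin{equation}\label{integral}
\int_M\big(\abs{\Rm}-CR-C\varrho^{-2}\big)_+^2\,dV\leq C.
\end{equation}
\end{thm}

\begin{cor}[Curvature of arbitrary 4d Ricci shrinkers]\label{cor}
Let $(M,g,f)$ be any 4d Ricci shrinker.
\begin{enumerate}
\item There are constants $A_k=A_k(M,g)$ with $\abs{\D^k\Rm}\leq A_kR^{1+k/2}$ on $M$ for all $k\geq0$. In particular, $\abs{\Rm}\leq A_0R$, and the curvature grows at most quadratically.
\item If $\mu(g)\geq\ul\mu$, then $\int_{B_r(p)}\abs{\Rm}^2\,dV\leq C(\ul\mu,\delta)\,r^{2+\delta}$ for all $r\geq1$ and $\delta>0$.
\end{enumerate}
\end{cor}

\begin{rem}
The set $\sB$ cannot be dispensed with, and $A_0$ cannot be bounded in terms of the entropy, since K\"ahler--Einstein surfaces of fixed volume do degenerate to orbifolds \cite{OSS16}. The example $S^2\times\RR^2$ shows that the exponent $2$ in Corollary \ref{cor}(2) cannot be lowered.

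The entropy bound is needed even for closed simply connected shrinkers. Ozuch \cite{Ozu26}, Broder--Lafuente \cite{BL26} and Chu--Stern \cite{CS26} constructed positive Einstein metrics on connected sums of arbitrarily many copies of $S^2\times S^2$. By the Gauss--Bonnet formula and Bishop's volume bound, these violate \eqref{integral} for any universal $C$.

One would ultimately like to replace $R$ by a constant in \eqref{pointwise}. This contains the open problem of whether all 4d shrinkers have bounded curvature, which we do not settle. Nor do we show that $\sB$ can be chosen within bounded distance of $p$.
\end{rem}

The inequality $\abs{\Rm}\leq A_0R$ was proved by Munteanu--Wang \cite{MW15} for 4d shrinkers with bounded scalar curvature. Cao--Ribeiro--Zhou \cite{CRZ21} obtained growth estimates when $R/f$ is small at infinity. Chow--Freedman--Shin--Zhang \cite{CFSZ20} proved quadratic curvature growth for smooth 4d shrinkers that arise as singularity models of closed Ricci flows, using the topology of the closed manifold. Corollary \ref{cor}(1) needs none of these assumptions. The compactness theorem has been extended to all dimensions by Li--Li--Wang \cite{LLW21}, and refined to bubble-tree convergence by Buzano--Yudowitz \cite{BY23}; these results concern bounded distances from $p$. The geometry at infinity has been studied by Bertellotti--Buzano \cite{BB25}, who assume a scalar curvature bound along an integral curve of $\D f$, and by Li--Zhang \cite{LZ26}, who assume a global one.\\

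Our main tool is Bamler's theory \cite{Bam20a,Bam23,Bam20b}, which Li--Wang \cite{LW20,LW24} extended to the flows of arbitrary Ricci shrinkers. We view a distant point of $M$ as a point of the associated flow shortly before the singular time. As in \cite{BB25,LZ26}, the potential forces blow-ups near such a point to split off a line. The new observation is that a bubble has lower entropy than $S^2\times\RR^2$, and that in the split models such low entropy occurs only along a single line. Two bubbles that are distinct at some scale therefore force the entropy to drop at that scale. A counting argument in the spirit of Cheeger--Naber \cite{CN13,CN15} then bounds their total number.

\section{The proof}

Throughout, $(M,g,f)$ is a 4d Ricci shrinker with $\mu(g)\geq\ul\mu$. Constants $C<\infty$ and $c>0$ depend only on $\ul\mu$ and may change from line to line. Recall that $R\geq0$ \cite{Che09}, and that
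\begin{equation}\label{growth}
\tfrac14\big(d(x,p)-20\big)_+^2\leq f(x)\leq\tfrac14\big(d(x,p)+20\big)^2,
\end{equation}
see \cite[Lem.~2.1]{HM11}. Set $\ell=(1+f)^{-1/2}$, so that $c\varrho^{-1}\leq\ell\leq C\varrho^{-1}$. Most of the work goes into finding points $q_1,\dots,q_n\in M$, with $n\leq C$, such that for all $k\geq0$
\begin{equation}\label{toshow}
\abs{\D^k\Rm}\leq C_k\,(R+\ell^2)^{1+k/2}\quad\text{on}\quad M\setminus\bigcup_{j=1}^nB_{\ell(q_j)}(q_j).
\end{equation}
Passing to a double cover raises the entropy by $\log2$, and \eqref{toshow} descends from the cover. We may therefore assume that \emph{$M$ is orientable}.\\

We first collect what we need about the associated Ricci flow. For $t<0$ let $\phi_t$ be the diffeomorphisms generated by $\abs t^{-1}\D f$, with $\phi_{-1}=\mathrm{id}$. Then $g_t=\abs t\phi_t^*g$ is a Ricci flow. With $\Box=\partial_t-\Delta$, the function $F=\abs t\,f\circ\phi_t$ satisfies
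\begin{equation}\label{Fid}
\abs{\D F}^2+t^2R=F,\quad \Hess F=\tfrac12g_t-\abs t\Rc,\quad \partial_tF=-\abs tR,\quad \Box F=-2.
\end{equation}
We write $B^t_r(x)$ for balls of $g_t$, and $W_1^t$ for the $1$-Wasserstein distance of $g_t$. The following facts hold without curvature assumptions and are invariant under parabolic rescaling.

\begin{enumerate}
\item[(a)] \emph{Heat kernel} (\cite[Thms.~7, 15]{LW20}, \cite[Sec.~3]{LW24}). There is a positive heat kernel $K(x,t;y,s)$ with the semigroup property, and
\[
K\leq C(t-s)^{-2},\qquad \int_MK(x,t;y,s)\,dV_t(x)\leq1.
\]
For $z=(x,t)$ and $s<t$, the measure $\nu_{z;s}=K(z;\cdot,s)\,dV_s$ has mass one. Its variance $\iint d_s^2\,d\nu_{z;s}\,d\nu_{z;s}$ is at most $H(t-s)$, with $H$ universal. The distance $W_1^s(\nu_{z;s},\nu_{z';s})$ is nondecreasing in $s$, and the same holds for any two conjugate heat flows of probability measures.

\item[(b)] \emph{Nash entropy} (\cite[Sec.~3 and Thm.~1.5]{LW24}). The function
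\[
\sN_z(\tau)=-\int_M\log K(z;\cdot,t-\tau)\,d\nu_{z;t-\tau}-2\log(4\pi\tau)-2
\]
is nonincreasing in $\tau$ and takes values in $[\ul\mu,0]$. There is a universal $\eps_0>0$ such that $\sN_z(r^2)\geq-\eps_0$ implies $\abs{\Rm}\leq(\eps_0r)^{-2}$ on $B^t_{\eps_0r}(x)\times[t-(\eps_0r)^2,t]$.

\item[(c)] \emph{Volume} (\cite[Thm.~1.2]{LW24}). We have $\Vol B^t_r(x)\leq Cr^4$. If $R\leq r^{-2}$ on this ball, then also $\Vol B^t_r(x)\geq cr^4$.

\item[(d)] \emph{Limits} (\cite[Thms.~2.5, 2.10, 2.18, 2.46]{Bam20b}, carried over to the flows of shrinkers in \cite[Sec.~6]{LW24}). Consider a sequence of such flows, points $z_i=(x_i,t_i)$ and scales $r_i>0$. Call $(z_i,r_i)$ \emph{pinched} if there is a number $W$ with $\sN_{z_i}(\tau r_i^2)\to W$ for all $\tau>0$. In this case the rescaled flows $r_i^{-2}g_{i,t_i+r_i^2\sigma}$, $\sigma<0$, subconverge to the self-similar flow of a complete connected orbifold shrinker $X$, which has isolated singularities and entropy $W$. On the regular part, the metrics and the measures $\nu_{z_i;\cdot}$ converge smoothly. The limit measure $\nu_\sigma$ is the probability measure $(4\pi\abs\sigma)^{-2}e^{-f_X-W}dV$, where $f_X$ is the potential of the limit flow, normalized as in \eqref{normalization} at time $-1$.
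\end{enumerate}

Following Fang--Li \cite{FL25}, for $z=(x,t)$ and $z'=(x',t')$ we put
\[
d^*(z,z')=\inf\big\{r>0:\ \abs{t-t'}\leq r^2,\ \ W_1^s(\nu_{z;s},\nu_{z';s})\leq r\text{ for }s=\max\{t,t'\}-r^2\big\}.
\]
The triangle inequality for $d^*$ follows from the monotonicity in (a). The $d^*$-ball of radius $r$ around $z$ is contained in Bamler's neighbourhood $P^*(z;r)$, so \cite[Thm.~1.4(ii)]{LW24} gives one more fact.

\begin{enumerate}
\item[(e)] \emph{Neighbourhoods.} If $t+r^2<0$ and $R\leq r^{-2}$ on $B^t_r(x)\times[t-r^2,t+r^2]$, then this set contains every $z'$ with $d^*((x,t),z')<cr$.
\end{enumerate}

We will work on the hypersurface $\Sigma=\{F=1\}$ in spacetime. The map $\pi(x,t)=\phi_t(x)$ identifies $\Sigma$ with $\{f>0\}\subset M$. Under this map $f=1/\abs t$, and the length $\abs t$ in the metric $g_t$ corresponds to the length $f^{-1/2}$ in the metric $g$. For $z=(x,t)\in\Sigma$ and $\tau=t-s>0$ we have
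\begin{equation}\label{moments}
\int F\,d\nu_{z;s}=1+2\tau,\qquad \int(F-1)^2\,d\nu_{z;s}\leq2\tau+6\tau^2,
\end{equation}
and
\begin{equation}\label{Rmean}
\int R\,d\nu_{z;s}\leq\min\{R(z),\,2/\tau\}.
\end{equation}
To see this, apply $\frac d{ds}\int v\,d\nu_{z;s}=\int\Box v\,d\nu_{z;s}$ to
\[
\Box F=-2,\qquad \Box(F-1)^2\geq-4(F-1)-2F,\qquad \Box R=2\abs{\Rc}^2\geq\tfrac12R^2.
\]
In the last case Jensen's inequality shows that $h(s)=\int R\,d\nu_{z;s}$ satisfies $h'\geq h^2/2$, which gives \eqref{Rmean}. These computations are justified by cutoffs $\chi=\eta(F/A)^2$ with $A\to\infty$. Indeed, $\abs{\Box\chi}\leq C/A$ and $\abs{\D\chi}^2\leq C\chi/A$, while $R\leq F/s^2$ and $\abs{\D R}\leq2\abs{\Rc}\sqrt F/\abs s$. After absorbing an arbitrarily small multiple of $\chi\abs{\Rc}^2$, the errors are supported in $\{F\geq A\}$. They are bounded in the first and third case and are $O(F)$ in the second, so they disappear by dominated convergence.\\

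We now examine the limits in (d) when the basepoints lie on $\Sigma$.

\begin{lemma}[Splitting]\label{split}
Let $(z_i,r_i)$ be pinched, with $z_i\in\Sigma_i$ and $r_i\to0$, and let $X$ be the limit. Assume either that $\abs{t_i}/r_i\to0$, or that $\abs{t_i}\leq r_i$ and $X$ is Ricci-flat. Then $X$ is smooth and splits as $\RR\times Y^3$. Along a subsequence, the functions $u_i=(F_i-1)/r_i$ converge locally uniformly to a time-independent unit speed coordinate on the $\RR$-factor.
\end{lemma}

\begin{proof}
Put $a_i=\abs{t_i+r_i^2\sigma}/r_i$. In the rescaled flows, \eqref{Fid} reads
\[
\abs{\D u_i}^2=1+r_iu_i-a_i^2R,\qquad \Hess u_i=\tfrac{r_i}2g-a_i\Rc,\qquad \partial_\sigma u_i=-a_iR.
\]
Under either assumption, the curvature terms tend to zero locally uniformly on the regular part. By \eqref{moments}, $u_i$ is bounded in $L^2(\nu_{z_i})$ at each rescaled time. Since the limit measure has positive density and $\abs{\D u_i}^2\leq1+r_i\abs{u_i}$, the functions $u_i$ are locally bounded on the regular part. Hence they subconverge there to a function $u$ with $\abs{\D u}=1$, $\Hess u=0$ and $\partial_\sigma u=0$.

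In an orbifold chart around a singular point, the parallel field $\D u$ extends across the origin and gives a unit vector fixed by the local group. This is impossible, because that group is nontrivial and acts freely on $S^3$. So $X$ is smooth, and $u$ splits off a line.
\end{proof}

We call a point $z=(x,t)\in\Sigma$ \emph{deep} if
\begin{equation}\label{deep}
\sN_z(t^2)\leq-\tfrac12.
\end{equation}
The threshold is chosen to lie between two entropies. A nontrivial flat cone $\RR^4/\Gamma$ has entropy $-\log\abs\Gamma\leq-\log2<-\frac12$, whereas $S^2\times\RR^2$ has entropy $\log2-1>-\frac12$. The first inequality is used in the next lemma, and the second in Lemma \ref{drop}.

\begin{lemma}[Points that are not deep]\label{shallow}
If $z\in\Sigma$ is not deep, then $\abs{\D^k\Rm}(z)\leq C_k(1+R(z))^{1+k/2}$ for all $k\geq0$.
\end{lemma}

\begin{proof}
By (b) and Shi's local estimates, it suffices to find $c>0$ such that
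\[
\sN_z\big(c/(1+R(z))\big)\geq-\eps_0.
\]
Suppose that this fails at points $z_i\in\Sigma_i$ that are not deep, with constants $c_i\to0$. The interval $[c_i,\sqrt{c_i}]$ has logarithmic length $L_i\to\infty$. Divide it into $\lfloor\sqrt{L_i}\rfloor$ parts of equal logarithmic length. On one of them, the monotone function $\tau\mapsto\sN_{z_i}(\tau/(1+R(z_i)))$ varies by at most $\abs{\ul\mu}/\lfloor\sqrt{L_i}\rfloor$. Let $r_i^2(1+R(z_i))$ be the geometric midpoint of that part. Along a subsequence, $(z_i,r_i)$ is then pinched with $W\leq-\eps_0$, and $r_i^2(1+R(z_i))\to0$.

By \eqref{Rmean}, the limit $X$ has $R\equiv0$. The identity
\begin{equation}\label{LapR}
\Delta R-\langle\D f,\D R\rangle=R-2\abs{\Rc}^2
\end{equation}
shows that $X$ is Ricci-flat, so $\Hess f_X=\frac12g_X$ at time $-1$. The gradient flow of $-f_X$ contracts $X$ by homotheties to the minimum point of $f_X$. Hence $X$ is a flat cone $\RR^4/\Gamma$, and $W=-\log\abs\Gamma$. As $W<0$, the group $\Gamma$ is nontrivial, and $\sN_{z_i}(r_i^2)<-\frac12$ for large $i$. Since $z_i$ is not deep, monotonicity gives $\abs{t_i}\leq r_i$. But then $X$ is smooth by Lemma \ref{split}, a contradiction.
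\end{proof}

It remains to count the deep points. For this we need the doubling property of $d^*$. The argument is a version of Bamler's covering argument \cite[Sec.~9]{Bam20a}.

\begin{lemma}[Doubling]\label{doubling}
There is $m=m(\ul\mu)$ such that every subset of $M\times(-\infty,0)$ with $d^*$-diameter at most $r$ is a union of $m$ sets with $d^*$-diameter at most $r/8$.
\end{lemma}

\begin{proof}
Rescale so that $r=1$. We have to bound the number of points $z_j=(x_j,t_j)$ in the set with mutual distances at least $\frac1{16}$. Let $\lambda>0$ be a small universal constant. The times $t_j$ lie in an interval of length one, so we may assume that $t_j\in[s+\lambda^2,s+2\lambda^2]$ for some $s$. For small $\lambda$, the definition of $d^*$ gives $W_1^s(\nu_{z_j;s},\nu_{z_k;s})>\frac1{32}$ for $j\neq k$. The variance bound then yields pairwise disjoint balls $B_j$ at time $s$ with $\nu_{z_j;s}(B_j)\geq\frac34$.

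At time $s-1$ the measures have mutual $W_1$-distance at most $1$ and variance at most $2H$. So a single ball $B$ of universal radius satisfies $\nu_{z_j;s-1}(B)\geq\frac34$ for all $j$. Let $v(y)=\nu_{y,s;s-1}(B)\in[0,1]$. The semigroup property gives $\int v\,d\nu_{z_j;s}\geq\frac34$, and hence
\[
\tfrac12\leq\int_{B_j}v\,d\nu_{z_j;s}\leq C\lambda^{-4}\int_{B_j}v\,dV_s.
\]
On the other hand, $\int_Mv\,dV_s\leq\Vol_{s-1}B\leq C$ by (a) and (c). Summing over $j$ proves the lemma.
\end{proof}

The next lemma is the main step.

\begin{lemma}[Two deep points force an entropy drop]\label{drop}
There is $\eps=\eps(\ul\mu)\in(0,\frac12)$ with the following property. If $z=(x,t)$ and $z'$ are deep, and $r=d^*(z,z')$ satisfies $\abs t/\eps\leq r\leq\eps$, then
\[
\sN_z(\eps r^2)-\sN_z(r^2/\eps)>\eps.
\]
\end{lemma}

\begin{proof}
Suppose that $z_i,z_i',r_i$ are counterexamples for $\eps_i\to0$. Then $r_i\to0$ and $\abs{t_i}/r_i\to0$. Since $\abs{t_i'}\leq\abs{t_i}+r_i^2$, we also have $\abs{t_i'}/r_i\to0$. Along a subsequence, $(z_i,r_i)$ is pinched, with $W\leq-\frac12$ because $z_i$ is deep. We work in the rescaled flows, where $z_i$ lies at time $0$ and $d^*(z_i,z_i')=1$. We may assume that the time of $z_i'$ converges to some $\sigma_*\in[-1,1]$.

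\emph{Step 1: the limit flow.} By Lemma \ref{split} the limit is $X=\RR\times Y$, and the convergence is smooth on all of $X\times(-\infty,0)$. The complete 3d shrinkers are $\RR^3$, $S^3/\Gamma$, $S^2\times\RR$, $\RR P^2\times\RR$ and the twisted quotient $(S^2\times\RR)/\mathbb Z_2$, see \cite{CCZ08}. The bound $W\leq-\frac12$ excludes $\RR^3$ and $S^2\times\RR$, and orientability excludes $\RR P^2\times\RR$. Thus
\[
X=(S^3/\Gamma)\times\RR\qquad\text{or}\qquad X=(S^2\times\RR^2)\big/\big((\omega,y_1,y_2)\sim(-\omega,y_1,-y_2)\big),
\]
with the standard shrinking flow, which becomes extinct at time $0$. Let $y$ denote the Euclidean variable, with $y_1=\lim u_i$. By \eqref{moments} we have $\int y_1^2\,d\nu_\sigma\leq2\abs\sigma$. So $\nu_\sigma$ is induced by the uniform measure on the sphere times the Gaussian of variance $2\abs\sigma$ in each coordinate, centred at $y=0$.

\emph{Step 2: the second heat kernel.} By the upper bound in (a) and parabolic regularity, the densities of $\nu_{z_i';\sigma}$ subconverge smoothly on $X\times(-\infty,\min\{0,\sigma_*\})$. Let $\nu'_\sigma$ be the limit, which solves the conjugate heat equation.

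No mass is lost in this limit. At time $-2$ this follows from the bound $W_1(\nu_{z_i},\nu_{z_i'})\leq1$. For other times, take a cutoff $\chi=\eta(\abs y/A)$ on $X$, which satisfies $\abs{\Box\chi}\leq CA^{-2}$. On compact time intervals,
\[
\Big|\frac d{d\sigma}\int\chi\,d\nu_{z_i';\sigma}\Big|\leq CA^{-2}+o(1)\qquad(i\to\infty).
\]
Hence the $\nu'_\sigma$ are probability measures, and they form a tight family for $\sigma\geq-2$. By (a), \eqref{moments}, \eqref{Rmean} and Fatou's lemma, $\nu'_\sigma$ has variance at most $H(\sigma_*-\sigma)$, and
\begin{equation}\label{limitbounds}
\int y_1^2\,d\nu'_\sigma\leq2(\sigma_*-\sigma),\qquad \int R\,d\nu'_\sigma\leq\frac2{\sigma_*-\sigma}.
\end{equation}
Since $R\geq1/\abs\sigma$ on $X$, the second bound shows that $\sigma_*\leq0$.

Next, let $K'$ be the density of $\nu'$. We claim that for all $\sigma<\sigma_*$,
\begin{equation}\label{limitentropy}
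\sN'(\sigma):=-\int\log K'\,d\nu'_\sigma-2\log\big(4\pi(\sigma_*-\sigma)\big)-2\leq-\tfrac12.
\end{equation}
Indeed, for large $i$ the corresponding quantity for $z_i'$ is at most $-\frac12$, since $z_i'$ is deep and $\abs{t_i'}/r_i\to0$. At time $\sigma$ the densities $K_i'$ have a common upper bound $\Lambda$. Applying Fatou's lemma to the nonnegative functions $K_i'\log(\Lambda/K_i')$, and using that all measures have mass one, gives \eqref{limitentropy}.

\emph{Step 3: the two limits agree.} Take $\sigma_j\nearrow\sigma_*$. By the variance bound there are $w_j\in X$ with $W_1^{\sigma_j}(\nu'_{\sigma_j},\delta_{w_j})\to0$. By tightness we may assume $w_j\to w$, and $y_1(w)=0$ by \eqref{limitbounds}. Monotonicity of $W_1$ on the limit flow gives
\[
\nu'_\sigma=\lim_{j\to\infty}\nu^X_{w_j,\sigma_j;\sigma}\qquad(\sigma<\sigma_*).
\]
If $\sigma_*<0$, then $\nu'$ is the conjugate heat kernel at the point $(w,\sigma_*)$ of a smooth flow with locally in time bounded curvature. In that case $\sN'(\sigma)\to0$ as $\sigma\nearrow\sigma_*$, contradicting \eqref{limitentropy}. So $\sigma_*=0$.

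On the universal cover of $X$, the heat kernel is the product of a Euclidean and a spherical one. The spherical factor is the heat kernel of the unit sphere at a time proportional to $\log(\sigma/\sigma_j)$. This time tends to infinity, so the spherical factor becomes uniform. Therefore $\nu'_\sigma$ is induced by the uniform measure times the Gaussian centred at $y(w)$.

If $X=(S^3/\Gamma)\times\RR$, then $y(w)=0$. Suppose that $X$ is the twisted quotient and $y_2(w)\neq0$. As $\sigma\nearrow0$, the Gaussians centred at $(0,\pm y_2(w))$ concentrate on disjoint sets. Thus $\sN'(\sigma)$ tends to the entropy of $S^2\times\RR^2$, which is $\log2-1>-\frac12$. This again contradicts \eqref{limitentropy}. So $y(w)=0$ in both cases, and $\nu'=\nu$.

The measures $\nu_{z_i;\sigma}$ and $\nu_{z_i';\sigma}$ now have the same limit and uniformly bounded variances. Their $W_1$-distance therefore tends to zero for every $\sigma<0$. Together with $\sigma_*=0$ this gives $d^*(z_i,z_i')\to0$, which contradicts $d^*(z_i,z_i')=1$.
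\end{proof}

We can now prove \eqref{toshow}. Let $\eps$ be as in Lemma \ref{drop}, let $t_*=\eps^2/100$, and let $\sS$ be the set of deep points with $\abs t\leq t_*$. For $z\in\sS$, \eqref{moments} gives $\int f\,d\nu_{z;-1}\leq3$, so $W_1^{-1}(\nu_{z;-1},\delta_p)\leq C$ by \eqref{growth}. Thus $\sS$ has $d^*$-diameter at most $C$. Call a finite set $T\subset\sS$ \emph{separated} if
\[
d^*(z,z')>\eps^{-1}\max\{\abs t,\abs{t'}\}\qquad\text{for all distinct }z,z'\in T.
\]
We claim that separated sets have at most $C$ elements.

Fix $z\in T$, and consider a distance $r=d^*(z,z')$ with $z'\in T\setminus\{z\}$. Either $\eps<r\leq C$, or $\sN_z$ drops by more than $\eps$ on $[\eps r^2,r^2/\eps]$. At most $\abs{\ul\mu}/\eps$ intervals of the second kind can be pairwise disjoint. So the distances from $z$ to the other points of $T$ meet at most $J=J(\ul\mu)$ of the dyadic intervals $(2^{j-1},2^j]$.

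Any finite set in which every point has this property has at most $m^J$ elements. This is clear for $J=0$. For the induction step, let $r>0$ be the diameter of the set, and use Lemma \ref{doubling} to split it into $m$ subsets of diameter at most $r/8$. Every point has distance at least $r/2$ from some point of the whole set. The dyadic interval containing that distance does not meet $[0,r/8]$. So each subset has the property with $J-1$ in place of $J$, and the claim follows.

Choose a separated set $T$ of maximal cardinality. For every $z\in\sS$ there is $z'\in T$ with $d^*(z,z')\leq\eps^{-1}\max\{\abs t,\abs{t'}\}$. Since $\abs{t-t'}\leq d^*(z,z')^2$, the choice of $t_*$ gives $\frac12\leq t/t'\leq2$. We can thus apply Lemma \ref{doubling} a bounded number of times to cover $\sS$ by at most $C$ sets of the form
\[
\{z':d^*(z,z')<cr\},\qquad z=(x,t)\in\sS,\quad r=\abs t/10,
\]
where $c$ is the constant from (e).

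Fix such a $z$, and let $P=B^t_r(x)\times[t-r^2,t+r^2]$. By \eqref{Fid}, $\abs{\D\sqrt F}\leq\frac12$ and $\abs{\partial_sF}\leq F/\abs s$. Hence $F\leq2$ and $R\leq F/s^2\leq r^{-2}$ on $P$. By (e), the above $d^*$-ball lies in $P$. Put $q=\pi(z)$, so that $f(q)=1/\abs t$. For $(x',s)\in P$ we have $d(\phi_t(x'),q)\leq r\abs t^{-1/2}$, and the curve $s\mapsto\phi_s(x')$ has speed at most $\sqrt F\abs s^{-3/2}\leq2\abs t^{-3/2}$. Therefore
\[
d(\pi(x',s),q)\leq\big(\tfrac1{10}+\tfrac1{50}\big)f(q)^{-1/2}<\ell(q).
\]
So $\pi(\sS)$ is covered by at most $C$ balls $B_{\ell(q)}(q)$. By \eqref{growth} and (c), the same is true of the region $\{f\leq1/t_*\}$. Any point of $M$ outside all these balls equals $\pi(z)$ for some $z\in\Sigma$ that is not deep. Near $z$ the metric $g_t$ is isometric to $\abs t\,g$ near $\pi(z)$, so Lemma \ref{shallow} gives
\[
\abs{\D^k\Rm}\leq C_k(R+1/f)^{1+k/2}\quad\text{at }\pi(z).
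\]
This proves \eqref{toshow}.\\

To treat the exceptional balls, we apply the conformal change used by Z.~Zhang \cite{Z10} and in \cite{HM15}, now at the scale $\ell$. Orientability is no longer assumed.

\begin{lemma}[Estimates at scale $\ell$]\label{local}
Let $q\in M$ and $\ell=\ell(q)$. Then $\int_{B_{2\ell}(q)}\abs{\Rm}^2\,dV\leq C$. Moreover, there is a set $\sB_q\ni q$ of at most $C$ points such that $\abs{\Rm}\leq C\,d(\cdot,\sB_q)^{-2}$ on $B_\ell(q)\setminus\sB_q$.
\end{lemma}

\begin{proof}
Since $\abs{\D\sqrt f}\leq\frac12$, on $B_{4\ell}(q)$ we have $R+\abs{\D f}^2\leq9\ell^{-2}$ and $\abs{f-f(q)}\leq12$. By (c), balls of radius $r\leq\ell$ centred in $B_{3\ell}(q)$ have volume between $cr^4$ and $Cr^4$. The metric $\tilde g=\ell^{-2}e^{f(q)-f}g$ is uniformly equivalent to $\ell^{-2}g$ on $B_{4\ell}(q)$. By \eqref{soliton},
\[
\widetilde{\Rc}=\tfrac12\,df\otimes df+\tfrac12\big(3-R-\abs{\D f}^2\big)g,
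\]
so $\abs{\widetilde{\Rc}}_{\tilde g}\leq C$ there. The theorem of Cheeger--Naber \cite{CN15} bounds $\int_{B_1}\abs{\Rm}^2$ on a 4-manifold in terms of a two-sided Ricci bound on $B_2$ and a lower volume bound for $B_1$. Applying it, after rescaling, to at most $C$ small $\tilde g$-balls gives
\[
\int_{B_{2\ell}(q)}\abs{\widetilde{\Rm}}^2_{\tilde g}\,dV_{\tilde g}\leq C.
\]
The conformal transformation law and \eqref{soliton} yield
\[
\abs{\Rm}\leq C\big(\ell^{-2}\abs{\widetilde{\Rm}}_{\tilde g}+\abs{\Rc}+\ell^{-2}\big).
\]
To bound the Ricci term, let $\zeta$ be a cutoff supported in $B_{3\ell}(q)$, with $\zeta=1$ on $B_{2\ell}(q)$ and $\abs{\D\zeta}\leq2/\ell$. By \eqref{LapR} and $\D R=2\Rc(\D f)$,
\[
2\int\zeta^2\abs{\Rc}^2=\int\Big(\zeta^2R+\big\langle2\zeta\D\zeta+\zeta^2\D f,\D R\big\rangle\Big)\leq C+\int\zeta^2\abs{\Rc}^2.
\]
This proves the first assertion.

Next, there is $\eps_1=\eps_1(\ul\mu)>0$ such that for $x\in B_\ell(q)$ and $r\leq\ell$,
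\begin{equation}\label{epsreg}
\int_{B_r(x)}\abs{\Rm}^2\,dV\leq\eps_1\quad\Longrightarrow\quad\abs{\Rm}(x)\leq4r^{-2}.
\end{equation}
Indeed, suppose that $\abs{\Rm}(x)>4r^{-2}$. Let $x'$ maximize $(r-d(x,\cdot))^2\abs{\Rm}$ on $B_r(x)$, and put $Q=\abs{\Rm}(x')$. The ball of radius $Q^{-1/2}$ around $x'$ lies in $B_r(x)$. On it we have $\abs{\Rm}\leq4Q$ and $\abs{\D f}\leq3Q^{1/2}$. The equation $\Delta\Rm-\D_{\D f}\Rm=\Rm+\Rm*\Rm$ shows that there, in the weak sense,
\[
\Delta\abs{\Rm}-\langle\D f,\D\abs{\Rm}\rangle\geq-CQ\abs{\Rm}.
\]
The mean value inequality and the lower volume bound now give $\int_{B_r(x)}\abs{\Rm}^2\geq c$, which proves \eqref{epsreg}.

For $x\in B_\ell(q)$, let $r(x)$ be the largest $r\leq\ell$ with $\int_{B_r(x)}\abs{\Rm}^2\leq\eps_1$. As $M$ is smooth, $\inf r(x)>0$. Among the balls $B_{r(x)}(x)$ with $r(x)<\ell$, we successively select balls $B_{r(x_j)}(x_j)$. Each is chosen disjoint from the previous ones, with radius at most twice the infimum of the radii still available. Each selected ball carries energy $\eps_1$, so the process stops after at most $C/\eps_1$ steps. Let $\sB_q$ consist of $q$ and the points $x_j$.

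If $r(x)<\ell$, then $B_{r(x)}(x)$ meets a selected ball of radius at most $2r(x)$, so $d(x,\sB_q)\leq3r(x)$. If $r(x)=\ell$, this inequality holds because $q\in\sB_q$. The second assertion now follows from \eqref{epsreg}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{estimate}]
Let $q_1,\dots,q_n$ be as in \eqref{toshow}, and set $\sB=\{p\}\cup\bigcup_j\sB_{q_j}$. Inside the balls $B_{\ell(q_j)}(q_j)$, the estimate \eqref{pointwise} follows from Lemma \ref{local}. Outside them it follows from \eqref{toshow}, since $\ell^2\leq C\varrho^{-2}\leq C\,d(\cdot,\sB)^{-2}$. For $C$ large, the integrand in \eqref{integral} vanishes outside these balls, and by Lemma \ref{local} each ball contributes a bounded amount.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Part (1) is trivial if $M$ is flat. Otherwise $R>0$, and $R\geq c_M\ell^2$ for some $c_M>0$. This is clear for compact $M$, and is the theorem of Chow--Lu--Yang \cite{CLY11} for noncompact $M$. So \eqref{toshow} gives the claimed bounds outside a compact set, and on that set they hold by positivity of $R$. Quadratic growth follows from $R\leq f$ and \eqref{growth}.

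For (2), recall from \cite[Thm.~1.7]{LW24} that $\int_{B_r(p)}\abs{\Rm}^{2-\gamma}\leq C(\ul\mu,\gamma)r^{2+2\gamma}$ for small $\gamma>0$ and $r\geq1$. Since $R\leq Cr^2$ on $B_r(p)$, we get $\int_{B_r(p)}R^2\leq C(\ul\mu,\gamma)r^{2+4\gamma}$. Also $\int_{B_r(p)}\varrho^{-4}\leq C\log(2+r)$ by (c). Now apply \eqref{integral}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By \cite[Thm.~1.1]{HM15}, a subsequence converges to an orbifold Ricci shrinker $M_\infty$. Let $\sB_i\subset M_i$ be the sets from Theorem \ref{estimate}. After passing to a further subsequence and labelling their points, each point either converges in $M_\infty$ or tends to infinity. Let $\sB_\infty$ be the set of limit points. It has at most $N$ elements and contains $\lim p_i$, and $d(\cdot,\sB_i)\to d(\cdot,\sB_\infty)$ locally uniformly.

By \eqref{pointwise} and $R\leq f$, the curvatures are locally uniformly bounded away from $\sB_\infty$. Noncollapsing and interior estimates for the soliton equation then give smooth convergence there. In particular, all singular points of $M_\infty$ belong to $\sB_\infty$, and \eqref{pointwise} passes to the limit.
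\end{proof}

\end{document}
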